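\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\hfk}{HFK^-}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\rot}{rot}
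\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\zip}{zip}
\DeclareMathOperator{\unzip}{unzip}

\title{Polyhedra and the knot Floer cube of resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the knot Floer homology $\hfk$ of a knot is the relative homology of an explicit pair of compact polyhedra, which can be read off from any diagram. A point of the polyhedron distributes a fixed amount of time among the strands at the crossings, subject to one elementary condition at each crossing. The description involves no Heegaard diagrams, braid presentations, twisted coefficients, or non-local relations. We also extend Ozsv\'ath and Szab\'o's cube of resolutions from closed braids to all knot diagrams. The main idea is to let the exponents of the monomials in the cube vary continuously, which turns the non-local relations into local inequalities.
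\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Knot Floer homology was defined by Ozsv\'ath and Szab\'o \cite{OShfk} and by Rasmussen \cite{Ras} by counting holomorphic disks. It now has several combinatorial descriptions. Grid diagrams give a complex generated by permutations \cite{MOS}. Bordered methods compute it by slicing a diagram and tensoring bimodules over algebras that grow with the number of strands \cite{PV,OSbordered}. Baldwin and Levine \cite{BL} compute the $\delta$-graded hat version from spanning trees.

The description closest to the link homologies of Khovanov and Rozansky \cite{KR} is the cube of resolutions of Ozsv\'ath and Szab\'o \cite{OScube}. Gilmore \cite{Gil} began its study by purely algebraic means. It was later used to relate knot Floer homology to HOMFLY-PT homology; see Manolescu \cite{Man} and Beliakova, Putyra, Robert, and Wagner \cite{BPRW}. The cube has three awkward features. It needs coefficients twisted by a parameter $t$. Its algebras are cut out by \emph{non-local} relations, one for each set of vertices of a resolution. Finally, it is defined only for closed braids with a basepoint. Gilmore points out that no intrinsic reason for the last restriction is known \cite[Section 1]{Gil}. (For HOMFLY-PT homology beyond braids, see Ballinger and Conners \cite{BC}.)

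This paper removes all three features. What is left is a description of $\hfk$ as the homology of a space.

Take any oriented diagram $D$ of a knot. Travel once around it carrying a clock with values in $\R/\Z$. Spend some time $\ell_i\ge 0$ on the $i$th passage through a crossing and no time on the edges, but advance the clock by half a period for each full turn of the tangent vector. Each crossing then sees two arcs of clock readings, one for each strand. We require that
\begin{quote}
\emph{the two arcs meet at every negative crossing, and\\ the two arcs cover the circle at every positive crossing.}
\end{quote}
The solutions with total time $j$ form a compact polyhedron. Multiplying it by one interval for each positive crossing gives a polyhedron $X_j(D)$. A subpolyhedron $Y_j(D)$ records where a single arc at a positive crossing already covers the circle. Full definitions are in Section~\ref{sec:definitions}. Throughout, $\F=\Z/2$.

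\begin{theorem}
\label{thm:intro}
For every diagram $D$ of a knot $K$,
\[
\hfk(K)\;\cong\;\bigoplus_{j}H_*\big(X_j(D),Y_j(D);\F\big)
\]
as bigraded $\F[U]$-modules. The total time $j$ determines the Alexander grading, and $U$ acts by spending one more unit of time on any one passage. Moreover, the cube of resolutions can be defined for $D$ itself, whether or not $D$ is a closed braid, and its homology is again $\hfk(K)$, up to extension of scalars.
\end{theorem}

The precise statement is Theorem~\ref{thm:main}. It follows that the genus, fiberedness, and the invariant $\tau$ can be read from these polyhedra (Corollary~\ref{cor:genus}). If all crossings are negative, then $Y_j$ is empty and $\hfk$ is the lattice homology of an explicit weight function on $\Z^n$ (Corollary~\ref{cor:lattice}). Lattice homology was introduced by N\'emethi \cite{Nem}, and its version for knots \cite{OSS} is defined from plumbing graphs. Spaces related to knot Floer homology have also been built from grid diagrams, by Sarkar \cite{Sar} and by Manolescu and Sarkar \cite{MS}. The polyhedra here are of a different kind: no moduli spaces, framings, or auxiliary choices enter their definition.

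The proof has two parts. In the first, we identify monomials in the edge variables of a resolution with connected components of a space of real solutions to local inequalities. The non-local relations then hold because those components are convex. This is in the spirit of the correspondence between toric line bundles and polytopes \cite{Bon,FLTZ}, and the modules that arise for general diagrams are conic modules in the sense of Bruns and Gubeladze \cite{BG}. An earlier interpretation of the non-local ideal, as an ideal quotient, is due to Gilmore \cite{Gil2}. In the second part, we prove invariance under the non-braid-like Reidemeister II move. Planarity enters there through one fact, that a simple closed curve has odd rotation number. Vogel's algorithm \cite{Vog} then reduces the theorem to closed braids.

Two limitations should be stated. We work in characteristic $2$. Also, the comparison with holomorphic disks rests on the theorem of \cite{OScube} for closed braids, and we prove nothing about the homotopy type of $X_j/Y_j$ beyond its homology.

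The paper is organized as follows. Section~\ref{sec:definitions} defines the polyhedra and the extended cube. Section~\ref{sec:replacement} proves a lemma that lets us modify the polyhedra locally, and Section~\ref{sec:crossings} applies it to a single crossing. Section~\ref{sec:nonlocal} recovers the cube from the polyhedra. Section~\ref{sec:reid2} treats the Reidemeister move. Section~\ref{sec:hfk} completes the proof and derives the corollaries.

\section{Definitions: Polyhedra and the Cube of Resolutions}
\label{sec:definitions}

Let $D$ be an oriented diagram of a knot $K$ with $n\ge1$ crossings, of which $n_+$ are positive and $n_-$ are negative. Let $G$ be the underlying directed 4-valent graph. Isotope $D$ so that both strands point almost vertically upward at each crossing. We call the outgoing edges at a crossing $a$ (left) and $b$ (right), and the incoming edges $c$ (left) and $d$ (right). The knot runs from $d$ to $a$ and from $c$ to $b$.

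Along an edge $e$, the tangent vector makes an integer number $r(e)$ of counterclockwise turns, up to a small error at the ends that we discard. For a closed directed path $\gamma$ in $G$, put $\rot(\gamma)=\sum_{e\in\gamma}r(e)$. If $\gamma$ is a simple closed curve, in $G$ or in a resolution of $D$, then $\rot(\gamma)=\pm1$. Put $\rot(D)=\sum_e r(e)$. It has the parity of the number of Seifert circles, so $\rot(D)\equiv n+1 \pmod 2$.

\subsection{Polyhedra associated to a diagram}

Number the passages of the knot through crossings $1,\dots,2n$ in order, and let $e_i$ be the edge after passage $i$. Fix $j\in\frac{n+1}{2}+\Z$. A \emph{schedule of length $j$} is a vector $\ell\in\R_{\ge0}^{2n}$ with $\sum\ell_i=j$. Given a schedule, set
\begin{equation}
\label{eq:clock}
T_1=0,\qquad T_{i+1}=T_i+\ell_i+\half r(e_i),
\end{equation}
and let $I_i\subset\R/\Z$ be the image of $[T_i,T_i+\ell_i]$. Since $T_{2n+1}$ is an integer, starting from a different passage only rotates all the arcs $I_i$ together.

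\begin{definition}
\label{def:polyhedra}
The polyhedron $X_j(D)$ consists of the pairs $(\ell,y)$, where $\ell$ is a schedule of length $j$ and $y\in[0,1]^{n_+}$ has one coordinate for each positive crossing, such that for each crossing, with passages $i$ and $i'$,
\[
I_i\cap I_{i'}\neq\emptyset\ \text{ if it is negative},\qquad
I_i\cup I_{i'}=\R/\Z\ \text{ if it is positive}.
\]
The point $(\ell,y)$ lies in $Y_j(D)$ if at some positive crossing either the $y$-coordinate is $0$ and the passage from $d$ to $a$ has $\ell_i\ge1$, or the $y$-coordinate is $1$ and the passage from $c$ to $b$ has $\ell_{i'}\ge1$.
\end{definition}

Adding $1$ to one coordinate $\ell_i$ defines a map of pairs $U\colon(X_j,Y_j)\to(X_{j+1},Y_{j+1})$. Its homotopy class does not depend on $i$. Indeed, sharing the extra unit between two consecutive passages enlarges their arcs and moves no other arc.

\begin{obs}
\label{obs:sphere}
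The pair $(X_j,Y_j)$ depends only on $D$ as a diagram on $S^2$. To see this, let $\theta_e=r(e)/2\in\R/\Z$. Changing $\theta$ by a coboundary rotates the two arcs at each crossing equally, so only the class of $\theta$ in $H^1(G;\R/\Z)$ matters. This class takes the value $\frac12$ on each simple directed cycle. Such cycles generate $H_1(G)$ because $G$ has an Eulerian circuit.
\end{obs}

\subsection{Module associated to a resolution}

Let $\K=\F((t))$. Choose an edge $e_0$, and give the edges weights $t_e=t$ for $e\ne e_0$ and $t_{e_0}=t^{1-2n}$. Then:
\begin{equation}
\label{eq:generic}
\text{a nonempty set of edges has }\textstyle\prod t_e=1\text{ if and only if it contains every edge.}
\end{equation}
A \emph{resolution} $S$ of $D$ replaces each crossing by a 4-valent vertex (the singularization) or by two bivalent vertices, one joining $c$ to $a$ and one joining $d$ to $b$ (the smoothing). Let $\sigma(S)$ be the number of 4-valent vertices. Define $\cL(S)$ to be the quotient of the Laurent polynomial ring $\K[x_e^{\pm1}]$ by the relations
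\begin{equation}
\label{eq:vertex}
\prod_{e\text{ out of }w}t_ex_e=\prod_{e\text{ into }w}x_e,
\end{equation}
one for each vertex $w$ of $S$. At each 4-valent vertex $w$ there is also a linear form
\[
L_w=t_ax_a+t_bx_b+x_c+x_d .
\]
Set $\widehat{\cA}(S)=\cL(S)/(L_w)_w$. If $S$ is disconnected, then $\cL(S)=0$ by \eqref{eq:generic}.

\begin{definition}
\label{def:module}
For an integer vector $m=(m_e)$, write $m(\gamma)=\sum_{e\in\gamma}m_e$ and $|m|=\sum_e m_e$. The monomial $x^m$ is \emph{admissible} if $m(\gamma)\ge0$ for each clockwise simple directed cycle $\gamma$ in $S$, and $m(\gamma)\ge1$ for each counterclockwise one. Let $\cM(S)\subset\cL(S)$ be the span of the admissible monomials, and let $\cA(S)$ be its image in $\widehat{\cA}(S)$.
\end{definition}

\subsection{Differential and gradings}

Suppose that $S'$ is obtained from $S$ by smoothing one 4-valent vertex. Then $\widehat\cA(S')=\widehat\cA(S)/(t_ax_a+x_c)$, and $(t_ax_a+x_c)(t_ax_a+x_d)=0$ in $\widehat\cA(S)$. So we have the quotient map $\widehat\cA(S)\to\widehat\cA(S')$, called \emph{unzip}, and the map $\widehat\cA(S')\to\widehat\cA(S)$ given by multiplication by $t_ax_a+x_d$, called \emph{zip}. We will see that both preserve the submodules $\cA$. Put
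\[
C(D)=\bigoplus_S\cA(S).
\]
The differential is the sum of the unzip maps at positive crossings and the zip maps at negative crossings. If $S$ smooths $s_+$ positive and $s_-$ negative crossings, then $x^m\in\cA(S)$ has Alexander and Maslov gradings
\begin{equation}
\label{eq:cubegradings}
A=\tfrac12\big(n+1+\rot(D)\big)-s_--|m|,\qquad M=2A+s_--s_+ .
\end{equation}
The variable $U$ acts as $x_{e_0}$.

\subsection{Main theorem}

We can now state Theorem~\ref{thm:intro} in full.

\begin{theorem}
\label{thm:main}
Let $D$ be any oriented diagram of a knot $K$, with $n\ge1$ crossings.
\begin{enumerate}
\item There are isomorphisms $H_k(X_j(D),Y_j(D);\F)\cong\hfk_M(K,A)$ commuting with $U$, where
\begin{equation}
\label{eq:gradings}
A=\tfrac{n+1}{2}+n_+-j,\qquad M=2A+k-n_+ .
\end{equation}
\item $C(D)$ is a chain complex, and $H_*(C(D))\cong\hfk(K)\otimes_\F\K$ as bigraded $\K[U]$-modules.
\end{enumerate}
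\end{theorem}

\section{Local Replacement}
\label{sec:replacement}

The conditions in Definition~\ref{def:polyhedra} are imposed one crossing at a time. We will need to exchange them for other local conditions, so we set up a language for doing this.

A \emph{piece} with a given finite set of ends is a polyhedron $P$ with a \emph{phase} $z_\eta\colon P\to\R/\Z$ for each end $\eta$, a proper function $P\to[0,\infty)$ called the \emph{duration}, and a free action of $\R/\Z$ that rotates all phases and preserves the duration. A map of pieces is a piecewise linear equivariant map that preserves phases and duration. We write $P\{k\}$ for $P$ with its duration raised by $k$.

A \emph{network} is a finite directed graph with a piece at each vertex, whose ends are the adjacent half-edges, and an element $\theta_e\in\R/\Z$ on each edge. Its \emph{realization} in length $j$ is the space of choices of one point in each piece such that the durations add up to $j$ and
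\[
z_{\text{head of }e}=z_{\text{tail of }e}+\theta_e\quad\text{for every edge }e,
\]
modulo simultaneous rotation. It is a compact polyhedron. Unless we say otherwise, the graph is $G$ and $\theta_e=r(e)/2$.

We also allow a vertex to carry a \emph{complex of pieces}. This is a bounded complex whose terms are formal sums of pieces and whose differentials are $\F$-linear combinations of maps. We write complexes in brackets, with the last term in degree $0$. Taking singular chains of all the realizations gives a multicomplex, and the \emph{homology of the network} is the homology of its total complex.

We use two kinds of coefficients. \emph{Untwisted} means $\F$. \emph{Twisted} means the rank one local system $\cT$ over $\K$ whose monodromy is $t_e$ when the phase at the tail of $e$ goes once around the circle. It descends to the quotient by rotation because $\prod_et_e=1$.

Call a map of complexes of pieces a \emph{fiberwise equivalence} if, for each value of the phases and the duration, it induces a quasi-isomorphism on the singular chains of the fibers.

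\begin{lemma}
\label{lem:replace}
A fiberwise equivalence at one vertex of a network induces an isomorphism on the homology of the network, with twisted or untwisted coefficients.
\end{lemma}

\begin{proof}
Put the mapping cone at the given vertex. We must show that the homology of the network vanishes. By filtering, we may assume that every other vertex carries a single piece. Remove the rotation by fixing one phase to be $0$.

Let $B$ be the compact polyhedron that records points of the other pieces, of total duration at most $j$, together with phases at the ends of the given vertex, subject to the edge conditions. The realization of each term of the cone maps to $B$. Its fibers are fibers of that term over a value of the phases and the duration. The coefficient system is pulled back from $B$.

The direct images of the sheaves of singular cochains form a complex of sheaves on $B$. By proper base change, its stalks compute the cohomology of the fibers of the cone, which is zero. Hence its hypercohomology is zero. Since the coefficients are a field, the homology of the network is zero too.
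\end{proof}

The lemma also applies to a group of vertices, together with the edges between them, regarded as one vertex. We use this only with untwisted coefficients.

\section{Crossings}
\label{sec:crossings}

All pieces in this section have the four ends $a,b,c,d$. We use real coordinates $u,v,p,q\ge0$, subject to
\[
u\equiv z_a-z_d,\quad v\equiv z_b-z_c,\quad p\equiv z_a-z_c,\quad q\equiv z_b-z_d\pmod 1 .
\]
Thus $u$ and $v$ are the times taken to go straight through the crossing, and $p$ and $q$ are the times taken to turn.

\subsection{Pieces from the polyhedra}

A point $(z;u,v)$ has duration $u+v$ and determines two arcs $[z_d,z_d+u]$ and $[z_c,z_c+v]$ in $\R/\Z$. Let $N$ be the piece where the arcs meet, and $P$ the piece where they cover the circle. Let $P_u$ and $P_v$ be the subpieces of $P$ where $u\ge1$ and where $v\ge 1$.

\begin{obs}
\label{obs:network}
Put $N$ at each negative crossing and $[P_u\oplus P_v\to P]$ at each positive crossing. The untwisted homology of this network in length $j$ is $H_*(X_j,Y_j;\F)$, and its twisted homology is $H_*(X_j,Y_j;\F)\otimes\K$.
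\end{obs}

Indeed, the times $u,v$ at all crossings determine the phases by \eqref{eq:clock}, so each realization is a set of schedules. The complex $[P_u\oplus P_v\to P]$ computes the homology of $P\times[0,1]$ relative to $P_u\times\{0\}\cup P_v\times\{1\}$. Mayer--Vietoris gives the same statement for all positive crossings at once. Finally, \eqref{eq:clock} lifts all phases to $\R$, which trivializes $\cT$. In this trivialization $U$ changes only by a nonzero scalar.

\subsection{Pieces from the cube}

For $w=0,1$, define
\[
Q_w=\{(z;u,v,p,q)\;:\;u+v=p+q+w\},\quad\text{with duration }u+v .
\]
Let $J=\{(z;p,q)\}$, with duration $p+q$. Write $\bu,\bv,\bp,\bq$ for the operations of adding $1$ to the corresponding coordinate. So $\bu,\bv\colon Q_0\{1\}\to Q_1$ and $\bp,\bq\colon Q_1\to Q_0$. Put $\lambda=\bu+\bv$ and $\nu=\bp+\bq$, and define
\[
\cX=\big[Q_0\{1\}\xrightarrow{\ \lambda\nu\ }Q_0\big],\qquad
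\cR=\big[Q_0\{1\}\xrightarrow{\ \lambda\ }Q_1\big].
\]
These will represent the singularization and the smoothing. There are chain maps
\[
\zip=(1,\nu)\colon\cR\to\cX,\qquad \unzip=(\nu\bu,\bu)\colon\cX\{1\}\to\cR,
\]
and their composite is $\nu\bu$.

The two kinds of pieces are related by forgetting $p$ and $q$. The image of $Q_0$ is $N$, because both conditions say that the arcs have lifts to $\R$ that intersect. Let $P^\flat$ be the image of $Q_1$. If $u,v<1$, then a point lies in $P^\flat$ exactly when its arcs overlap at both ends, that is, when they cover the circle. So $P^\flat\subset P$, and the two agree where $u,v<1$. They also agree where $u,v\ge1$. Set $P^\flat_u=P^\flat\cap P_u$ and $P^\flat_v=P^\flat\cap P_v$.

\begin{lemma}
\label{lem:crossing}
There are fiberwise equivalences
\begin{enumerate}
\item $\cR\to J\{1\}$,
\item $\Cone(\zip)\to N$,
\item $\Cone(\unzip)\to[P_u^\flat\oplus P_v^\flat\to P^\flat]\to[P_u\oplus P_v\to P]$.
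\end{enumerate}
\end{lemma}

\begin{proof}
All the fibers are finite sets.

(1) The map forgets $u$ and $v$. Fix $(z;p,q)$. The points of $Q_1$ over it are the values of $u$ in a coset of $\Z$ with $0\le u\le p+q+1$, and there is at least one. The points of $Q_0$ correspond to pairs of consecutive values. So the fiber of $\cR$ is the cellular chain complex of a path.

(2) The map forgets $p$ and $q$ on the term in degree $0$. Cancelling the identity component of $\zip$ leaves $[Q_1\xrightarrow{\nu}Q_0]$. As in (1), its fiber over $(z;u,v)$ is the chain complex of a path. This path is nonempty exactly over $N$.

(3) After the change of basis $(f,g)\mapsto(f+g,g)$ in the middle term, the cone is
\[
\Big[Q_0\{2\}\xrightarrow{(\nu\bv,\ \nu\bu)}Q_0\{1\}\oplus Q_0\{1\}\xrightarrow{(\bu,\ \bv)}Q_1\Big].
\]
Send $Q_1$ to $P^\flat$ by forgetting $p$ and $q$. Send the middle summands to $P^\flat_u$ and $P^\flat_v$ through $\bu$ and $\bv$, and send the first term to zero. Fix $(z;u,v)$, and let $k$ be the number of points of $Q_1$ over it.
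\begin{itemize}
\item If $u,v<1$, then $k\le1$, and all three complexes have fiber $\F^k$ in degree $0$.
\item If exactly one of $u,v$ is at least $1$, then all three fibers are acyclic.
\item If $u,v\ge1$, then $k\ge1$, and the first fiber is $\F^{k-1}\to\F^k\oplus\F^k\to\F^k$. The kernel of its second map is the diagonal copy of $\F^k$. Its first map is the boundary map of a path into that diagonal. The homology is therefore $\F$ in degree $1$. It maps isomorphically to the homology of the other two fibers, which are both $\F^2\to\F$.\qedhere
\end{itemize}
\end{proof}

\section{Non-local Relations}
\label{sec:nonlocal}

In this section we compute the networks built from $\cX$ and $\cR$, and see the non-local relations appear on their own.

Let $S$ be a resolution. Write $Z(S)$ for the realization, in all lengths, of the network with $Q_0$ at each singularized crossing and $J$ at each smoothed one. A \emph{lift} of a point of $Z(S)$ is a choice of real lifts $\tilde z$ of all phases such that, at each vertex of $S$, the coordinates $u,v,p,q$ that occur are the actual differences of the lifts. The only conditions at a vertex then say that
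\begin{equation}
\label{eq:local}
\text{each outgoing }\tilde z\text{ is at least each incoming }\tilde z .
\end{equation}
A lift determines integers $m_e$ by
\begin{equation}
\label{eq:edge}
\tilde z_{\text{head of }e}-\tilde z_{\text{tail of }e}=\half r(e)-m_e .
\end{equation}
The time spent along a closed directed path $\gamma$ is $m(\gamma)-\frac12\rot(\gamma)$, and the total duration is $|m|-\frac12\rot(D)$.

For fixed $m$, let $\Pi_m$ be the set of solutions of \eqref{eq:local} and \eqref{eq:edge}, modulo overall translation. It is a convex polyhedron. A system of difference inequalities is solvable exactly when no cycle gives a contradiction. So $\Pi_m$ is nonempty if and only if $m(\gamma)\ge\frac12\rot(\gamma)$ for all simple directed cycles, which says that $x^m$ is admissible. Two lifts of one point differ by an integer at each vertex. Therefore
\begin{equation}
\label{eq:cover}
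Z(S)=\Big(\coprod_m\Pi_m\Big)\Big/\,\Gamma,\qquad \Gamma=\Z^{\{\text{vertices of }S\}}/\Z ,
\end{equation}
and $\Gamma$ acts freely.

\begin{lemma}
\label{lem:monomials}
The twisted homology of $Z(S)$ is $\cM(S)$, concentrated in degree $0$. At a singularized crossing, the operators $\bp\bu$, $\bq\bv$, $\bp\bv$, and $\bq\bu$ act as $t_ax_a$, $t_bx_b$, $x_c$, and $x_d$.
\end{lemma}

\begin{proof}
Trivialize $\cT$ on $\Pi_m$ using the lifts at the tails of the edges, and write $x^m$ for the resulting generator of $H_0(\Pi_m)$. Raising the lifts at a vertex $w$ by one adds $1$ to $m_e$ on its outgoing edges and subtracts $1$ on its incoming edges. It also changes the trivialization by the product of the outgoing weights. We orient the monodromy so that this identification is \eqref{eq:vertex}.

If $S$ is connected, then $\Gamma$ permutes the $\Pi_m$ freely, and the homology is $\cM(S)$. If $S$ is disconnected, then raising all lifts on one component fixes every $m$ and acts by a scalar different from $1$, by \eqref{eq:generic}. In that case the homology of $\Gamma$ with these coefficients vanishes, as does $\cM(S)$.

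The operator $\bp\bu$ raises the lift at the tail of $a$, so it acts as $t_ax_a$. The operator $\bp\bv$ lowers the lift at the head of $c$, so it acts as $x_c$. The other two are similar.
\end{proof}

In particular $\lambda\nu$ acts as $L_w$, and $\nu\bu$ acts as $t_ax_a+x_d$.

Let $R(S)\subset\cL(S)$ be the image of the polynomial ring $\K[x_e]$. Suppose that $S$ is connected. An integer cochain that is nonnegative on all directed cycles is cohomologous to a nonnegative one, by the usual construction of potentials from shortest paths. So $R(S)$ is the semigroup ring of
\[
\Sigma=\{m\in H^1(S;\Z)\;:\;m(\gamma)\ge0\text{ for all directed cycles }\gamma\}.
\]
This semigroup is normal and has rank $\sigma(S)+1$. By Hochster's theorem \cite{Hoc}, $R(S)$ is Cohen--Macaulay.

\begin{lemma}
\label{lem:regular}
If $S$ is connected, then the $L_w$ form a regular sequence on $\cM(S)$, and $\cM(S)/(L_w)_w\cM(S)\cong\cA(S)$.
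\end{lemma}

\begin{proof}
A monomial $x^m$ is admissible exactly when $2m-r\in\Sigma$. The map $m\mapsto2m-r$ therefore identifies $\cM(S)$ with a direct summand of $\K[\Sigma]$, regarded as a module over its subring $\K[2\Sigma]\cong R(S)$. Hence $\cM(S)$ is a maximal Cohen--Macaulay $R(S)$-module.

Now consider a point of $\operatorname{Spec}R(S)/(L_w)_w$ over an algebraic closure of $\K$. At each 4-valent vertex, the pairs $\{t_ax_a,t_bx_b\}$ and $\{x_c,x_d\}$ have the same sum and the same product, so they are equal. We can thus partition the edges into closed circuits along which $x_e=t_{e'}x_{e'}$ whenever $e'$ follows $e$. By \eqref{eq:generic}, the coordinates vanish on a circuit unless it contains every edge. So the spectrum is a finite union of lines, and all coordinates are nonzero away from the origin.

There are $\sigma(S)$ forms $L_w$, and they cut the dimension from $\sigma(S)+1$ to $1$. They are therefore regular on $\cM(S)$, and the quotient has depth $1$. It follows that the quotient embeds in its localization at $\prod_ex_e$, which is $\widehat\cA(S)$.
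\end{proof}

\begin{prop}
\label{prop:cube}
For every diagram $D$, the zip and unzip maps preserve the modules $\cA(S)$. There is an isomorphism of $\K[U]$-modules
\[
H_*(C(D))\cong\bigoplus_jH_*(X_j(D),Y_j(D);\F)\otimes\K
\]
that matches the gradings \eqref{eq:cubegradings} and \eqref{eq:gradings}.
\end{prop}

\begin{proof}
By Observation~\ref{obs:network} and Lemmas~\ref{lem:replace} and~\ref{lem:crossing}, the right side is the twisted homology of the network with $\Cone(\zip)$ at the negative crossings and $\Cone(\unzip)$ at the positive ones. The chain complex of this network is a cube. Its vertex $S$ is the network with $\cX$ at the singularized crossings and $\cR$ at the smoothed ones.

Replace each $\cR$ by $J\{1\}$. By Lemma~\ref{lem:monomials}, the homology at the vertex $S$ is then the Koszul homology of the $L_w$ on $\cM(S)$. By Lemma~\ref{lem:regular}, this is $\cA(S)$, in degree $0$. Projection to $H_0$ at each vertex is thus a quasi-isomorphism onto a cube with vertices $\cA(S)$.

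It remains to identify the edge maps, which are $\K[x_e]$-linear. In degree $0$, the map $\unzip$ followed by $\cR\to J\{1\}$ just forgets $u$ and $v$. It preserves lifts, so it sends $x^m$ to $x^m$. It becomes surjective after inverting the variables, and $\zip\circ\unzip=\nu\bu=t_ax_a+x_d$. Since $\cA(S)$ embeds in $\widehat\cA(S)$, this shows that $\zip$ is multiplication by $t_ax_a+x_d$.

The generator $x^m$ at the vertex $S$ has length and homological degree
\[
j=|m|-\half\rot(D)+s_-+n_+,\qquad k=s_-+n_+-s_+ .
\]
Substituting these in \eqref{eq:gradings} gives \eqref{eq:cubegradings}. The operator $x_{e_0}$ adds one unit of time to the passage after $e_0$, so it corresponds to $U$ up to a nonzero scalar. Such a scalar can be removed by rescaling in each Alexander grading.
\end{proof}

We now compare with the original cube. Let $D$ be a closed braid running clockwise, with $e_0$ an outermost edge. The algebra that Ozsv\'ath and Szab\'o assign to $S$ is the quotient of $\K[x_e]$ by the $L_w$ and by the non-local relations
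\begin{equation}
\label{eq:nonlocal}
\Big(\prod_{e\text{ with tail in }W}t_e\Big)\prod_{e\text{ leaving }W}x_e\;=\prod_{e\text{ entering }W}x_e,
\end{equation}
where $W$ ranges over sets of vertices. (They cut $e_0$ in two. The relation for the set of all vertices makes the two resulting variables proportional, and this accounts for our weight $t_{e_0}$. The sets $W$ and $W^c$ then give the same relation.) Their zip and unzip maps and their gradings agree with ours.

\begin{obs}
\label{obs:braid}
For such a closed braid, $C(D)$ is the complex of \cite{OScube}.
\end{obs}

Indeed, every simple directed cycle in a resolution is clockwise, so $\cM(S)=R(S)$. By Lemma~\ref{lem:regular}, it is enough to see that the relations \eqref{eq:nonlocal} generate the kernel of $\K[x_e]\to R(S)$. This is clear if $S$ is disconnected, since both quotients are zero. Otherwise, suppose that $m,m'\ge0$ differ by the coboundary of a function $\phi$ on the vertices. Apply \eqref{eq:nonlocal} to the sets $\{\phi\ge i\}$ one after another. Each exponent moves monotonically from $m_e$ to $m'_e$, so it stays nonnegative.

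\section{Non-braid-like Reidemeister Move II}
\label{sec:reid2}

Let $D'$ be obtained from $D$ by a Reidemeister II move on two oppositely oriented strands $\alpha$ and $\beta$, lying on different edges of $D$. The move creates one crossing of each sign, and the bigon between them is a directed cycle. Coefficients in this section are untwisted.

\begin{prop}
\label{prop:reid2}
There are isomorphisms
\[
H_k(X_j(D),Y_j(D))\cong H_{k+1}(X_{j+2}(D'),Y_{j+2}(D'))
\]
that commute with $U$. They preserve the gradings \eqref{eq:gradings}.
\end{prop}

The last sentence holds because $n$ increases by $2$ and $n_+$ by $1$. The rest of the proof has three steps. The first simplifies the two new crossings by a fiberwise equivalence. The second compares the result with a pair of plain strands; this comparison is not fiberwise, and it uses the rest of the diagram. The third removes the plain strands.

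\subsection{Simplifying the two crossings}

Name the strands so that $\alpha$ meets the negative crossing first. Then $\beta$ meets the positive crossing first. The values of $\theta$ on the bigon add up to $\frac12$. After changing $\theta$ by a coboundary, we may take them to be $0$ on the edge of $\alpha$ and $\frac12$ on the edge of $\beta$.

Lift the clock to $\R$ along each strand. Then $\alpha$ sweeps out $[a_0,x]$ at the negative crossing and $[x,a_1]$ at the positive one. The strand $\beta$ sweeps out $[b_0,y]+\frac12$ at the positive crossing and $[y,b_1]$ at the negative one. Put
\[
\ell_\alpha=a_1-a_0,\qquad \ell_\beta=b_1-b_0,\qquad \xi=a_0-b_1,\qquad \eta=a_1-b_0-\tfrac32 .
\]
Note that $\eta-\xi=\ell_\alpha+\ell_\beta-\frac32$.

Use $N$ at the negative crossing and $[P^\flat_u\oplus P^\flat_v\to P^\flat]$ at the positive one. The condition $N$ says that $\xi\le k\le x-y$ for some integer $k$. The condition $P^\flat$ says that $x-y\le k+\frac12$ and $k\le\eta$ for some integer $k$. Together they say that
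\begin{equation}
\label{eq:strip}
\lceil\xi\rceil\le x-y\le\lfloor\eta\rfloor+\half .
\end{equation}
This strip is nonempty exactly when $[\xi,\eta]$ contains an integer.

Fix $a_0,a_1,b_0,b_1$. The fiber of the term $P^\flat$ is the intersection of the strip with the rectangle $[a_0,a_1]\times[b_0,b_1]$. The fibers of the other two terms are cut out by $x\le a_1-1$ and by $y\ge b_0+1$, respectively. All three are convex. On the rectangle, $x-y$ ranges over $[\xi,\eta+\frac32]$. On either smaller rectangle, when it is nonempty, $x-y$ ranges over $[\xi,\eta+\frac12]$. So if the strip is nonempty, it meets each of these rectangles that is nonempty.

For $i,i'\in\{0,1\}$, define pieces
\[
V_{ii'}=\{\ell_\alpha\ge i,\ \ell_\beta\ge i'\},\qquad
E_{ii'}=V_{ii'}\cap\{[\xi,\eta]\cap\Z\ne\emptyset\},
\]
with duration $\ell_\alpha+\ell_\beta$. We have shown that forgetting $x$ and $y$ is a fiberwise equivalence from the two crossings to
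\[
\mathcal E=[E_{10}\oplus E_{01}\to E_{00}].
\]

\subsection{Comparison with plain strands}

The inclusions of pieces give chain maps
\begin{equation}
\label{eq:zigzag}
V_{11}[1]\longleftarrow E_{11}[1]\longrightarrow\mathcal E,
\end{equation}
where $[1]$ places a piece in degree $1$ and the second map is the diagonal.

\begin{lemma}
\label{lem:parity}
With the crossings of $D$ at the other vertices, both maps in \eqref{eq:zigzag} induce isomorphisms on the homology of the network.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:replace} and~\ref{lem:crossing} and a filtration argument, we may assume that each other vertex carries $Q_0$ or $J$. This determines a resolution of $D$.

As in \eqref{eq:cover}, the realization with $V_{00}$ is the quotient of a disjoint union of convex polyhedra by a free action of a lattice. All the other realizations are subspaces of it. So it suffices to prove the lemma for their preimages in one nonempty convex polyhedron $\Pi$.

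The polyhedron $\Pi$ is defined by difference inequalities. Hence its image under $(\ell_\alpha,\ell_\beta,\xi)$ is cut out by $\ell_\alpha,\ell_\beta\ge0$ and by one inequality for each directed path outside the move that runs from an exit ($a_1$ or $b_1$) to an entrance ($a_0$ or $b_0$). The four kinds of paths give
\[
\ell_\alpha\le M_\alpha,\qquad \ell_\beta\le M_\beta,\qquad \xi\ge\xi_0,\qquad \eta\le\eta_0 ,
\]
where a bound is infinite if there is no path of that kind.

We claim that \emph{each finite bound lies in $\frac12+\Z$.} The best bound comes from a path that repeats no vertex. Close this path up through the new crossings, by following $\alpha$, following $\beta$, turning at the negative crossing, or turning at the positive crossing. The result is a simple closed curve, so the total time spent along it is $\frac12$ modulo $1$. In the four cases, the time spent in the new crossings is congruent to $\ell_\alpha$, $\ell_\beta$, $-\xi$, and $\eta$. The inequality is obtained by setting the time spent outside to zero. This proves the claim.

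Write $E_{ii'}$ as the union over $k\in\Z$ of the convex sets $E_{ii'}^k$ where $\xi\le k\le\eta$. The indices $k$ of the sets that contain a given point form an interval. So, by Mayer--Vietoris, $E_{ii'}$ has the homology of the graph with a vertex for each nonempty $E^k_{ii'}$ and an edge for each nonempty $E^k_{ii'}\cap E^{k+1}_{ii'}$.

If $M_\alpha<i$ or $M_\beta<i'$, then $V_{ii'}$ is empty. Otherwise, the inequalities above and the relation $\eta-\xi=\ell_\alpha+\ell_\beta-\frac32$ give
\begin{align*}
E^k_{ii'}\ne\emptyset&\iff \xi_0\le k\le\eta_0\ \text{ and }\ M_\alpha+M_\beta\ge\tfrac32,\\
E^k_{ii'}\cap E^{k+1}_{ii'}\ne\emptyset&\iff \xi_0\le k\le\eta_0-1\ \text{ and }\ M_\alpha+M_\beta\ge\tfrac52 .
\end{align*}
Here we used the claim: if an integer lies between $\xi_0$ and $\eta_0$, then $\eta_0-\xi_0\ge1$, so the lower bound $i+i'$ on $\ell_\alpha+\ell_\beta$ imposes nothing further. In particular, the graph does not depend on $(i,i')$ as long as $M_\alpha\ge i$ and $M_\beta\ge i'$. There are three cases.
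\begin{itemize}
\item Both $M_\alpha$ and $M_\beta$ are less than $1$. Then both equal $\frac12$. All the $E_{ii'}$ are empty, and so is $V_{11}$.
\item Exactly one is less than $1$, say $M_\beta$. Then $V_{11}$, $E_{11}$, and $E_{01}$ are empty, and $E_{10}\to E_{00}$ is an isomorphism on homology. All three terms of \eqref{eq:zigzag} are acyclic.
\item Both are at least $1$. Then both are at least $\frac32$. The graph is a nonempty path if $\eta_0-\xi_0\ge1$, and is empty otherwise. The convex set $V_{11}$ is nonempty exactly when $\eta_0-\xi_0\ge\frac12$. By the claim, these two conditions are equivalent. So either all five sets are empty or all have the homology of a point.
\end{itemize}
In each case both maps are quasi-isomorphisms.
\end{proof}

\subsection{Removing the plain strands}

The piece $V_{11}$ consists of two independent strands, on which one spends times $\ell_\alpha-1\ge0$ and $\ell_\beta-1\ge0$, with the duration raised by $2$. Rotation numbers add along $\alpha$ and $\beta$, so the network with $V_{11}$ is the network of $D$ with two such strands inserted.

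Absorb each strand into the next crossing by adding its time to the next passage. The conditions $N$, $P$, $P_u$, and $P_v$ are closed and are preserved when an arc is lengthened. So this map is onto, its fibers are closed intervals, and it is a fiberwise equivalence.

We have now connected the network of $D'$ to the network of $D$, with the length shifted by $2$ and the homological degree by $1$. Every map that we used commutes with adding a unit of time at a crossing of $D$. This proves Proposition~\ref{prop:reid2}.\qed

\section{Identification with Knot Floer Homology}
\label{sec:hfk}

We need two results from the literature.

\begin{theorem}[Ozsv\'ath--Szab\'o {\cite[Theorem 1.2]{OScube}}; see also {\cite[Section 9]{Gil}}]
\label{thm:OS}
If $D$ is a closed braid diagram of a knot $K$ with a distinguished outermost edge, then the homology of its cube of resolutions over $\K$ is isomorphic to $\hfk(K)\otimes_\F\K$ as a bigraded $\K[U]$-module.
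\end{theorem}

\begin{theorem}[Vogel \cite{Vog}]
\label{thm:vogel}
Every oriented knot diagram on $S^2$ can be turned into a closed braid by finitely many Reidemeister II moves, each of which creates two crossings between oppositely oriented edges of different Seifert circles.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $H(D)=\bigoplus_jH_*(X_j(D),Y_j(D);\F)$, graded by \eqref{eq:gradings}. By Observation~\ref{obs:sphere}, Proposition~\ref{prop:reid2}, and Theorem~\ref{thm:vogel}, we have $H(D)\cong H(D')$ for a clockwise closed braid diagram $D'$ of $K$. By Proposition~\ref{prop:cube}, Observation~\ref{obs:braid}, and Theorem~\ref{thm:OS},
\[
H(D')\otimes\K\cong H_*(C(D'))\cong\hfk(K)\otimes\K .
\]
A finitely generated bigraded $\F[U]$-module is determined by the ranks of the powers of $U$ between its graded pieces. These ranks are unchanged by extension of scalars, so $H(D)\cong\hfk(K)$. This is part (1). Part (2) follows by applying Proposition~\ref{prop:cube} to $D$.
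\end{proof}

The top nonzero Alexander grading of $\hfk(K)$ is the genus of $K$ \cite{OSgenus}. The group in that grading has dimension one exactly when $K$ is fibered \cite{Ghi,Ni}. The top Alexander grading of a class that is not $U$-torsion is $-\tau(K)$ \cite[Appendix A]{OST}. Theorem~\ref{thm:main} translates these facts as follows.

\begin{corollary}
\label{cor:genus}
Let $j_0$ be the least $j$ for which $H_*(X_j,Y_j;\F)\neq0$. Let $j_1$ be the least $j$ for which this group contains a class that no power of $U$ kills. Then
\[
g(K)=\tfrac{n+1}{2}+n_+-j_0,\qquad \tau(K)=j_1-\tfrac{n+1}{2}-n_+ .
\]
The knot is fibered if and only if $H_*(X_{j_0},Y_{j_0};\F)$ has dimension one.
\end{corollary}

Finally, suppose that all crossings of $D$ are negative. Say that a schedule \emph{admits} $\mathbf k\in\Z^n$ if at each crossing, with passages $i<i'$ and corresponding coordinate $k$ of $\mathbf k$,
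\[
[T_i,T_i+\ell_i]\cap[T_{i'}-k,\,T_{i'}+\ell_{i'}-k]\ne\emptyset .
\]
For a cube $\kappa$ of the standard cubical structure on $\R^n$, let $w(\kappa)$ be the least $j$ for which a single schedule of length $j$ admits all vertices of $\kappa$. Computing $w(\kappa)$ is a linear program. Let $W_j$ be the union of the cubes with $w\le j$.

\begin{corollary}
\label{cor:lattice}
If $K$ has a diagram with only negative crossings, then $\hfk(K)\cong\bigoplus_jH_*(W_j;\F)$, and $U$ is induced by the inclusions $W_j\subset W_{j+1}$.
\end{corollary}

\begin{proof}
Let $U$ act by adding $1$ to $\ell_{2n}$. This does not change $T_1,\dots,T_{2n}$, so the set of admitted points can only grow. Hence $W_j$ is the union of the cubes whose vertices are all admitted by a single schedule of length exactly $j$.

The points admitted by a schedule $\ell\in X_j$ are the lattice points of a nonempty box. Consider the compact polyhedron of pairs consisting of a schedule $\ell\in X_j$ and a point of its box. It maps onto $X_j$ and onto $W_j$, with convex fibers in both cases. So both maps are isomorphisms on homology, and they are compatible with $U$.
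\end{proof}

\begin{example}
Let $D$ be the closure of $\sigma_1^{-3}$, a diagram of the left-handed trefoil. Here $A=2-j$. With indices modulo $6$, the condition at the crossing with passages $i$ and $i+3$ is that the interval
\[
[\,\ell_{i+1}+\ell_{i+2},\ j-\ell_{i+4}-\ell_{i+5}\,]
\]
contains an element of $\frac12+\Z$. So $X_0$ is empty, and $X_1$ is convex and nonempty. For $j=2$, the element can be $\frac12$ or $\frac32$ at each crossing, so $W_2$ lies in a 3-cube. Two opposite vertices of this cube would force $\sum\ell_i\le\frac32$. The other six vertices, and the six edges between them, do occur. Thus $W_2$ is a hexagon. We obtain one class with $(M,A)=(2,1)$ and two classes with $(M,A)=(0,0)$ and $(1,0)$. These are the generator of the tower, its image under $U$, and the torsion class of $\hfk$.
\end{example}

\end{document}
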